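# Two rational parabolics generate a congruence subgroup

Claude

*Autonomous unpublished manuscript*

## The Lyndon–Ullman conjecture and finite λ-continued fractions

**Abstract.** We prove that a finitely generated subgroup of SL₂(ℚ) which is dense in SL₂(ℝ) and contains a nontrivial unipotent element is S-arithmetic. This proves the Lyndon–Ullman conjecture that two parabolic matrices with rational parameter 0<|q|<4 never generate a free group, and it identifies the group they generate. It also determines the numbers with a finite λ-continued fraction for every rational λ²<4, and answers the Greenberg–Shalom question for subgroups of SL₂(ℤ) of critical exponent greater than 1/2.

## 1. Introduction

Janvresse, Rittaud and de la Rue [JRR] study the λ-continued fractions
$$[a_0,a_1,a_2,\dots]_\lambda=a_0\lambda+\cfrac1{a_1\lambda+\cfrac1{a_2\lambda+\cdots}},\qquad a_i\in\mathbb Z,\quad a_i\ne0\ (i\ge1),$$
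for all 0<λ<2, beyond the values 2cos(π/k) treated by Rosen [Ro]. The arithmetic of these fractions is governed by the group
$$G_q=\langle A,B_q\rangle,\qquad A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad B_q=\begin{pmatrix}1&0\\q&1\end{pmatrix},\quad q=\lambda^2 .$$
Its orbits describe the numbers with a finite expansion, and its relations describe the coincidences between finite expansions.

**Previous results.** The group $G_q$ is free for |q|≥4 (Sanov, Brenner). The *Lyndon–Ullman conjecture* says that it is not free for any rational q with 0<|q|<4. The problem goes back to [LU], is Problem 15.83 of the Kourovka Notebook, and was stated as a conjecture in [KK].

- Kim and Koberda [KK] proved it for numerators at most 27 other than 24.
- Detinko, Flannery and Hulpke [DFH] verified S-arithmeticity of $G_q$ by computer for particular q.
- Nyberg-Brodda [NB] conjectured an exact description of $G_q$ for prime denominators and proved it for numerators at most 4. He records that the non-free rational parameters were not even known to be dense in (0,4).
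- Brody, Fisher, Mj and van Limbeek [BFML] deduced S-arithmeticity from the unproved *Greenberg–Shalom hypothesis*, which says that a discrete Zariski-dense subgroup with dense commensurator is a lattice. In SL₂(ℝ) that hypothesis was known for finitely generated groups [Gr] and for normal subgroups of lattices [KM, FML].

**New results.** For a Fuchsian group Δ let
$$\delta(\Delta)=\limsup_{R\to\infty}\tfrac1R\log\#\{g\in\Delta: d(i,gi)\le R\}$$
be its critical exponent. For a finite set S of primes, ℤ[1/S] is the ring obtained by inverting them.

**Theorem A.** *Let Γ≤SL₂(ℚ) be dense in SL₂(ℝ), and put Δ=Γ∩SL₂(ℤ). Suppose δ(Δ)>1/2, which holds whenever Γ contains a nontrivial unipotent element. Then Δ has finite index in SL₂(ℤ).*

*If moreover Γ≤SL₂(ℤ[1/m]) for some m, then Γ is commensurable with SL₂(ℤ[1/T]), where T is the set of primes at which Γ is unbounded.*

**Theorem B.** *Let q=r/s be in lowest terms, with s≥1 and 0<|q|<4. Then*
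$$G_q=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in \mathrm{SL}_2(\mathbb Z[1/s]) :\ a\equiv d\equiv1,\ c\equiv0 \pmod r\right\}.$$
*In particular $G_q$ is not free.*

This proves the conjectures of Lyndon–Ullman and of Nyberg-Brodda.

**Corollary C.** *Let 0<λ<2 with λ²=r/s in lowest terms. Let $\mathcal U\le(\mathbb Z/r)^\times$ be generated by −1 and the primes dividing s. A real number has a finite λ-continued fraction if and only if it equals λm/n with m,n coprime integers such that either $n\bmod r\in\mathcal U$, or $r\mid n$ and $m\bmod r\in\mathcal U$.*

Here all expansions are allowed, not only those produced by the algorithm of [JRR]. For λ=3/2, for example, one gets exactly the rationals whose reduced numerator or denominator is divisible by 3.

**Corollary D.** *A subgroup of infinite index in SL₂(ℤ) with critical exponent greater than 1/2 has discrete commensurator in SL₂(ℝ).*

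The case δ≤1/2 is not treated here.

**Plan.** Section 2 gives a short elementary proof of non-freeness, independent of the rest. Its counting argument, which we call *folding*, is the main new idea. Sections 3–5 combine folding with entropy methods to show that Γ has maximal growth. Section 6 passes from maximal growth to finite index, and Section 7 deduces the remaining statements.

## 2. An elementary proof of non-freeness

Since $G_{-q}=G_q$, assume q=λ²=r/s∈(0,4). Put
$$J=\begin{pmatrix}0&-1/\lambda\\ \lambda&0\end{pmatrix},\qquad\text{so that}\qquad JAJ^{-1}=B_q^{-1}.$$

Suppose $G_q$ is free. Being nonabelian, it is then free on $A,B_q$. The map ℤ∗ℤ/2→PSL₂(ℝ) given by A and J is therefore injective on a subgroup of index 2. Its kernel is finite and normal, hence trivial.

A *word of length k* is an expression
$$g=JA^{n_1}J\cdots A^{n_{k-1}}J,\qquad n_i\ne0,$$
considered up to sign. Let c(g) be its lower left entry. Distinct words lie in distinct double cosets ⟨A⟩g⟨A⟩. Also c(g)≠0, since otherwise $gAg^{-1}$ would commute with A.

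Let $N_k(\rho)$ be the number of words of length k with |c(g)|≤ρ. We will use the identity
$$c(gA^ng')=c(g)c(g')(n+\xi),\qquad \xi=g'(\infty)-g^{-1}(\infty).\tag{2.1}$$
If the nonzero integers are listed in order of increasing |n+ξ|, the m-th satisfies |n+ξ|≤m.

**Step 1: the number $h=\sup_k\frac1k\log N_k(1)$ satisfies 0<h<∞.**

A word of length k is $D^{-1}$ times an integer matrix of determinant $D^2$, where $D=(rs)^{k/2}$. Its double coset is determined by the lower left entry of this integer matrix and by the diagonal entries modulo that entry. Hence $N_k(1)\le2D^3$, and h<∞.

The element JA is elliptic of infinite order. So the words $(JA)^{k-1}J$ have arbitrarily small |c|. By (2.1), some $N_k(1)$ is at least 2, and h>0.

**Step 2: small values of c are rare.**

Append $A^nJA^{n'}J$ to a word, choosing n and n′ of ranks $m_1$ and $m_2$ in the lists above. This multiplies |c| by at most $4m_1m_2$. The number of pairs with $4m_1m_2\le X$ is asymptotic to $\frac14X\log X$. Fix an integer X≥2 for which it is at least $2e^{2h}X$. Appending j times gives
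$$N_k(X^{-j})\,(2e^{2h}X)^j\le N_{k+2j}(1)\le e^{h(k+2j)}.$$
Thus
$$N_k(X^{-j})\le e^{hk}(2X)^{-j}.\tag{2.2}$$

**Step 3: folding produces too many small values.**

Choose $k_0$ such that $h_0=\frac1{k_0}\log N_{k_0}(1)$ satisfies
$$h_0\log2>2(h-h_0)\log X.\tag{2.3}$$
Let k be a large multiple of $k_0$. Concatenate $k/k_0$ words of length $k_0$ with |c|≤1, working from left to right and using the first-ranked exponent at each junction. This gives a set W of $M=e^{h_0k}$ words of length k with |c|≤1. On W, the initial exponents $(n_1,\dots,n_i)$ take at most $Ce^{hi}$ values, with C independent of k and i.

Take j maximal with $X^j\le M/2$, and cut ℝ/ℤ into $X^j$ equal arcs. By Cauchy–Schwarz, at least $M^2X^{-j}/2$ ordered pairs g≠g′ in W have g(∞) and g′(∞) in the same arc. For each such pair, (2.1) gives an integer n with
$$|c(g^{-1}A^ng')|\le X^{-j}.$$

If n≠0, this product is a word of length 2k, and it determines the pair. If n=0, let i be the first index at which the exponents of g and g′ differ. The product then reduces to a word of length 2(k−i). That word, together with the exponents $(n_1,\dots,n_i)$ of g, determines the pair. By (2.2),
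$$\tfrac12M^2X^{-j}\le\sum_{i=0}^{k-1}Ce^{hi}N_{2(k-i)}(X^{-j})\le C'e^{2hk}(2X)^{-j}.$$
Hence $2^j\le2C'e^{2(h-h_0)k}$. Since $j\sim h_0k/\log X$, this contradicts (2.3) as k→∞. So $G_q$ is not free. ∎

## 3. Preliminaries for Theorem A

In Sections 3–6, Γ is dense and δ(Δ)>1/2. In particular Δ is non-elementary, hence Zariski dense. We prove that Δ has finite index in SL₂(ℤ).

### 3.1 Reduction and notation

By density, Γ contains an elliptic element of non-integral trace, and such an element has infinite order. So Γ∩SL₂(ℤ[1/S]) is non-discrete in SL₂(ℝ) for some finite set S.

Choose S minimal and replace Γ by this intersection. This does not change Δ. The new group is non-discrete and Zariski dense, so it is still dense. The set S is nonempty. By minimality, Γ is discrete in $\mathrm{SL}_2(\mathbb R)\times \mathrm{SL}_2(\mathbb Q_p)$ for **each** p∈S.

The letter v ranges over S∪{∞}. Let $X_\infty=\mathbb H$ be the hyperbolic plane, and let $X_p$ be the Bruhat–Tits tree with edges of length log p. Given a coordinate on $\mathbb P^1(\mathbb Q_p)$, the vertices of $X_p$ are the balls of $\mathbb Q_p$. With base points $o_\infty=i$ and $o_p=\mathbb Z_p$, put
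$$|g|_v=d(o_v,go_v)=2\log\|g\|_v .$$
For a set V of places put $|g|_V=\sum_{v\in V}|g|_v$, and give $X_V=\prod_{v\in V}X_v$ the sum metric. Changing coordinates changes lengths by O(1).

A ball of radius R in $X_v$ is covered by $O(e^R)$ sets of any fixed diameter. So discreteness gives
$$\#\{g\in\Gamma:|g|_\infty\le x,\ |g|_p\le y\}\le Ce^{x+y}\qquad(p\in S).\tag{3.1}$$

For a nonempty open set O⊂SL₂(ℝ), the set Γ∩O is not covered by finitely many proper subspaces of $M_2(\mathbb Q)$. Consequently:

(∗) Given finitely many nonzero linear forms on the spaces $M_2(\mathbb Q_v)$, some element of Γ∩O is a zero of none of them.

### 3.2 Elements bounded at the real place

Fix ω∈Γ which is elliptic of infinite order in SL₂(ℝ). By (3.1), ω is hyperbolic at every p∈S.

**Lemma 1.** *Let p∈S, and use a coordinate in which ω(x)=κx with $|\kappa|_p<1$. There are a finite set Φ⊂Γ and a bounded set Ω⊂SL₂(ℝ) with the following property. For every n there is a set $P_n\subset\Phi^n\cap\Omega$ of $2^n$ elements which map $\mathbb Z_p$ onto pairwise disjoint balls in $\mathbb Z_p$.*

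*Proof.* Let Ω be a bounded open neighbourhood of 1. By compactness there are finitely many nonempty open sets $O_i$ such that every $g\in\overline\Omega$ satisfies $gO_i\subset\Omega$ for at least two indices i. By (∗), choose $f_i\in\Gamma\cap O_i$ with the points $f_i(0)\in\mathbb P^1(\mathbb Q_p)$ finite and distinct.

For large j, the elements $\omega^jf_i\omega^j$ map $\mathbb Z_p$ onto disjoint balls in $\mathbb Z_p$. Choose such a j with $\omega^j$ so close to 1 in SL₂(ℝ) that $\omega^jf_i\omega^j\in O_i$ for all i. Let Φ consist of these elements. Every product lying in Ω has two one-letter extensions lying in Ω, which gives $P_n$. ∎

### 3.3 A contracting semigroup

The following constructions are in the spirit of [AMS] and [Qu].

By (∗) and compactness, there are a finite set F⊂Γ and $c_0>0$ with this property: for any linear forms $L_v$, one for each place, some f∈F satisfies $|L_v(f)|_v\ge c_0\|L_v\|$ for all v.

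In particular, for any g,g′ some f∈F has $\|gfg'\|_v\gg\|g\|_v\|g'\|_v$ for all v. Since Γ is unbounded at each place, it contains elements g that are large at all places at once. Using the forms tr(fg), we obtain τ∈Γ which is hyperbolic at all places. Until the end of Section 5, use coordinates in which τ is diagonal at each place, with attracting point 0.

Put $D_v=\{|x|_v\le1/2\}$ and $D=\prod_vD_v$. Let Π be the semigroup of those g∈Γ that map $\{|x|_v\le1\}$ into $D_v$ for every v.

Given g∈Γ, choose $f_2\in F$ and then $f_1\in F$ so that the lower right entry of $f_1gf_2$ has size $\gg\|g\|_v$ at each place. For a fixed large j, we obtain a map
$$\pi:\Gamma\to\Pi,\qquad \pi(g)=\tau^jf_1gf_2\tau^j .$$
It has bounded fibres and changes lengths by O(1).

Let g∈Π have entries a,b,c,d at the place v. Then $|a|,|b|,|c|<|d|$, and $|cx+d|\asymp|d|$ on $D_v$. Hence $gD_v$ has diameter $O(|d|^{-2})=O(e^{-|g|_v})$, and
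$$|gg'|_v=|g|_v+|g'|_v+O(1)\qquad(g,g'\in\Pi).\tag{3.2}$$
At a finite place there is no error term, and $g\mathbb Z_p$ is a ball of radius exactly $e^{-|g|_p}$. The decomposition
$$g=\begin{pmatrix}1&g(0)\\0&1\end{pmatrix}\begin{pmatrix}1/d&0\\0&d\end{pmatrix}\begin{pmatrix}1&0\\c/d&1\end{pmatrix}$$
gives, for g,g′∈Π,
$$\|g^{-1}g'\|_v\asymp\max\bigl(|d/d'|,\ |d'/d|,\ |dd'(g(0)-g'(0))|\bigr).\tag{3.3}$$

Call a finite set W⊂Π *level* if each $|g|_p$ is constant on W and $|g|_\infty$ varies by at most 1. Call W a *packing* if the sets gD, g∈W, are disjoint. A product of packings is a packing, and cardinalities multiply.

If g,g′ belong to a level set and gD meets g′D, then by (3.3) $g^{-1}g'$ lies in a fixed finite subset of Γ. Together with the pigeonhole principle, this gives:

(∗∗) If all lengths of elements of E⊂Γ are at most n, then π(E) contains a level packing of size at least $\#E/(n+2)^{C}$.

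Finally, fix a finite set $W_0\subset\Pi$ on which each $|g|_p$ is constant and such that $W_0^{-1}W_0$ generates a Zariski-dense group. To find it, partition Δ according to $f_1$, $f_2$ and the bounded numbers $|\pi(g)|_p$. One of the finitely many parts, say Y, is Zariski dense. By the Tits alternative, the group generated by $\pi(Y)^{-1}\pi(Y)$ contains a free group of rank 2. So a finite subset of π(Y) will do.

## 4. A p-adic dimension formula

Let μ be a finitely supported probability measure on SL₂(ℚ) whose support generates a Zariski-dense group. Let $Y_n=g_1\cdots g_n$ be its random walk, and let $h=\lim H(Y_n)/n$, where H denotes Shannon entropy. At the real place we use the following theorem.

**Theorem (Hochman–Solomyak [HS, Theorem 1.1]).** *The unique μ-stationary measure on $\mathbb P^1(\mathbb R)$ is exact dimensional, of dimension min(1,h/ℓ), where $\ell=\lim\frac1n\mathbb E|Y_n|_\infty$.*

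Their Diophantine hypothesis holds because the entries are rational. We need an analogue for several primes at once. Its proof follows Hochman's strategy [Ho], which becomes much shorter in the ultrametric setting.

**Proposition 2.** *Suppose that, for each p∈S and in some fixed coordinate, every g∈supp μ maps $\mathbb Z_p$ onto a ball in $\mathbb Z_p$ of radius $p^{-k_p}$, where $k_p\ge1$ does not depend on g. Put $Q=\prod p^{k_p}$ and $Z=\prod_{p\in S}\mathbb Z_p$. Let $x=\lim Y_n(0)\in Z$. Then*
$$\lim_{n\to\infty}\tfrac1nH(x\bmod Q^n)=\min(h,\log Q).$$

*Proof.* Write $[x]_n=x\bmod Q^n$ and $H_n=H([x]_n)$, and let ν be the law of x. We have $x=Y_n(y)$, where y has law ν and is independent of $Y_n$. The residue $[x]_n$ is a function of $Y_n$. Given $Y_n$, the residues $[x]_{n+m}$ and $[y]_m$ determine each other. Therefore
$$I(Y_n;[x]_{n+m}\mid[x]_n)=H_{n+m}-H_n-H_m\ge0.\tag{4.1}$$
So $\theta=\lim H_n/n$ exists, and θ≤min(h, log Q).

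A superscript (p) will mean that the p-coordinate is omitted. It suffices to prove:
$$\text{if }\theta<h,\text{ then }\theta\ge\theta^{(p)}+k_p\log p\ \text{ for some }p\in S.\tag{4.2}$$
Indeed, in that case $\theta^{(p)}\le\theta<h$. Induction on #S, starting from the empty set, gives $\theta^{(p)}=\log Q-k_p\log p$, and hence θ=log Q. So assume θ<h.

**Step 1: finding a good scale.** Write $Y_n(y)=\rho+Q^nu(y)$, where $\rho\in\{0,\dots,Q^n-1\}$ represents $[x]_n$. Then
$$u(y)=\frac{ay+b}{cy+1},\qquad a\in Z^\times,\quad b\in Z,\quad c\in\prod p\mathbb Z_p .$$
Such maps form a group. Let $[u]_j$ denote (a,b,c) mod $Q^j$, which is the image of u in $\mathrm{PGL}_2(\mathbb Z/Q^j)$. Put $\mathcal F_j=(\rho,[u]_j)$.

There is an integer M, independent of n, such that $\mathcal F_{Mn}$ determines $Y_n$ up to sign. To see this, fix p and three points of $\mathbb Z_p$ that are rational in the original coordinate. Their images under $Y_n$ have height $e^{O(n)}$. Distinct rational points of that height are at p-adic distance at least $e^{-O(n)}$.

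The numbers $\mathsf e_j=H([u]_{j+1}\mid\mathcal F_j)$ are at most 3 log Q. By the previous paragraph,
$$\sum_{j<Mn}\mathsf e_j\ge(h-\theta)n-o(n).$$
So there is κ>0 such that, for large n, a proportion at least κ of the indices j<Mn have $\mathsf e_j\ge\kappa$.

Fix L≥1 and put
$$\mathsf i_j=I([u]_{j+L};[u(y)]_{j+L}\mid\mathcal F_j),\qquad \mathsf r_j=H_{j+L}-H_j-H_L\ge0 .$$
By the chain rule and (4.1),
$$\sum_{j<Mn}\mathsf i_j\le L\cdot I(u;[u(y)]_{Mn+L}\mid\rho)=o(n).$$
The average of $\mathsf r_j$ over j<Mn tends to $L\theta-H_L$. By Markov's inequality, we can choose j=j(n)≥L with
$$\mathsf e_j\ge\kappa,\qquad \mathsf i_j=o(1),\qquad \mathsf r_j\le\tfrac4\kappa(L\theta-H_L+1).\tag{4.3}$$
Here and below, o(1) refers to n→∞ with L fixed.

**Step 2: an approximate symmetry of ν.** Let u,u′ be conditionally independent copies of u given $\mathcal F_j$. Given $\mathcal F_j$, the variable $[u]_{j+1}$ has at most $Q^3$ values. Since $\mathsf e_j\ge\kappa$, the probability that $[u]_{j+1}\ne[u']_{j+1}$ is bounded below.

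Since $\mathsf i_j=o(1)$, Pinsker's inequality shows that the measures uν and u′ν, reduced modulo $Q^{j+L}$, are at expected total variation distance o(1).

So there is a realization for which $\sigma=u^{-1}u'$ has three properties. It is trivial modulo $Q^j$. It is nontrivial modulo $Q^{j+1}$. It preserves ν mod $Q^{j+L}$ up to o(1) in total variation. As j≥L,
$$\sigma^i(y)\equiv y+iQ^jP(y)\pmod{Q^{j+L}},$$
where P∈Z[y] has degree at most 2 and its coefficients are not all divisible by Q. Choose p for which they are not all divisible by $p^{k_p}$ in $\mathbb Z_p$.

Let $\mathcal C$ be the group of permutations of $Z/Q^{j+L}$ generated by the $(Q/p^{k_p})^L$-th power of σ. It has order at most $Q^L$, and it preserves both $[y]_j$ and $[y^{(p)}]_{j+L}$. The $\mathcal C$-average $\bar\nu$ of ν mod $Q^{j+L}$ is within o(1) of ν mod $Q^{j+L}$.

**Step 3: the symmetry forces entropy.** The p-marginal of ν has no atoms. Otherwise its heaviest atoms would form a finite set invariant under a Zariski-dense group.

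The possible polynomials P form a compact set of nonzero polynomials over $\mathbb Z_p$. So for each η>0 there is $b_0$, independent of P, L and n, such that $|P(y_p)|_p\ge p^{-b_0}$ with probability at least 1−η. At such a point the $\mathcal C$-orbit has at least $p^{k_pL-b_0}$ elements. Since $\bar\nu$ is uniform on orbits, for $L\ge b_0$ we have, under $\bar\nu$,
$$H([y]_{j+L}\mid[y]_j,[y^{(p)}]_{j+L})\ge(1-\eta)(k_pL-b_0)\log p .$$
Under ν the same holds up to o(1). Indeed, a conditional entropy with at most $Q^L$ conditional values is uniformly continuous in total variation.

Conditioning on the first j steps of the walk, as in (4.1), also gives $H([y^{(p)}]_{j+L}\mid[y]_j)\ge H_L^{(p)}$. Adding the two estimates and using (4.3),
$$H_L+\tfrac4\kappa(L\theta-H_L+1)\ \ge\ H_{j+L}-H_j\ \ge\ H^{(p)}_L+(1-\eta)(k_pL-b_0)\log p-o(1).$$
Let n→∞, divide by L, and let L→∞, passing to subsequences on which p is constant. Then let η→0. This proves (4.2). ∎

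## 5. Folding forces maximal growth

Let {U,V}={{∞},S}, in either order. Define
$$\alpha_V=\lim_{t\downarrow0}\ \limsup_{n\to\infty}\frac1n\log\#\{g\in\Gamma:|g|_V\le n,\ |g|_U\le tn\}.$$
By (3.1), $\alpha_V\le1$. By Lemma 1, $\alpha_S>0$. Also $\alpha_\infty\ge\delta(\Delta)>1/2$.

Write $\alpha=\alpha_V$. The definition implies, uniformly for 0≤R=O(n),
$$\#\{g\in\Gamma:|g|_V\le R,\ |g|_U\le o(n)\}\le e^{\alpha R+o(n)}.\tag{5.1}$$

**Lemma 3 (folding).** *Fix x,y≥0. Let $E_n\subset\Pi$ consist of elements with $|g|_V\le xn$ and $|g|_U\le yn$. Suppose the points $go_V$, $g\in E_n$, are at mutual distance at least 1/2. Then*
$$\liminf_{n\to\infty}\tfrac1n\log\#E_n\le\alpha x+y/2 .$$

*Proof.* Fix z>y/α. By the definition of α and (∗∗), for infinitely many n there is a level set E′⊂Π with
$$|b|_V\le zn,\quad |b|_U=o(n)\quad(b\in E'),\qquad \#E'\ge e^{\alpha zn-o(n)}.$$
Let E be a level subset of $E_n$ with $\#E\ge e^{-o(n)}\#E_n$. For a,a′∈E and b,b′∈E′ put
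$$u=b'b^{-1},\qquad w=a'ua^{-1}=(a'b')(ab)^{-1}.$$

The points $(ab)^{-1}o_U$ lie in a ball covered by $e^{yn+o(n)}$ sets of diameter 1. By Cauchy–Schwarz, the number of quadruples (a,b,a′,b′) with $|w|_U\le1$ is at least
$$(\#E\,\#E')^2e^{-yn-o(n)}.\tag{5.2}$$

Let $C_1$ be a large constant. By (3.1), only $e^{o(n)}$ values of u satisfy $|u|_v\le C_1$ for some v∈V. They account for at most $(\#E)^2\,\#E'\,e^{o(n)}$ quadruples. This is negligible compared with (5.2), because αz>y. Discard these quadruples. We bound the number of remaining ones with a given w.

Fix v∈V and temporarily drop it from the notation. The Gromov product $(g|g')=\frac12(|g|+|g'|-|g^{-1}g'|)$ satisfies
$$(g|g'')\ge\min\{(g|g'),(g'|g'')\}-O(1).\tag{5.3}$$
By (3.2), and because E′ is level,
$$(a'^{-1}|b')=O(1),\qquad (u|b')=\tfrac12|u|+O(1).$$
Since $|u|>C_1$, (5.3) gives $(a'^{-1}|u)=O(1)$. Symmetrically $(a^{-1}|u^{-1})=O(1)$, and so $(u|ua^{-1})=|u|+O(1)$. Another use of (5.3) gives $(a'^{-1}|ua^{-1})=O(1)$. Equivalently,
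$$(a'|w)=|a'|+O(1).$$

By (5.3), and because E is level, any two choices of a′ for the same w give points $a'o_v$ at bounded distance. This holds for every v∈V. By the separation hypothesis, w determines a′ up to O(1) choices. Using $w^{-1}$, the same is true of a. Once a and a′ are chosen, u is determined.

If b′ and $\tilde b'$ both occur with this u, then (5.3) gives $(b'|\tilde b')\ge\frac12|u|-O(1)$ at each v∈V. Summing over V,
$$|b'^{-1}\tilde b'|_V\le2zn-|u|_V+O(1)\le2(x+z)n-|w|_V+O(1).$$
Also $|b'^{-1}\tilde b'|_U=o(n)$. By (5.1), the number of remaining quadruples with the given w is at most
$$\exp\bigl(2\alpha(x+z)n-\alpha|w|_V+o(n)\bigr).$$

Sum over w with $|w|_U\le1$ and $|w|_V\le2(x+z)n$, using (5.1) again. The total is at most $e^{2\alpha(x+z)n+o(n)}$. Comparing with (5.2) gives $2\log\#E\le(2\alpha x+y)n+o(n)$. ∎

**Lemma 4.** *Let W be a level packing, with $k=\max_W|g|_V$ and $l=\max_W|g|_U$. Then*
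$$\min(\log\#W,\ k)\le\alpha k+l/2+O(1),$$
*where the constant does not depend on W.*

*Proof.* Let μ be the law of $ww_0$, where w∈W and $w_0\in W_0$ are independent and uniform. Its support generates a Zariski-dense group. Conditioning on the letters from $W_0$ and using the packing property gives h≥log #W.

Let $E_n\subset\operatorname{supp}Y_n$ be a maximal set satisfying the separation condition of Lemma 3. That lemma applies with x=k+O(1) and y=l+O(1). It remains to show
$$\liminf\tfrac1n\log\#E_n\ge\min(h,k)-O(1).$$

If V=S, then $\#E_n$ is the number of distinct residue classes $Y_n(Z)$ modulo $Q^n$, where log Q=k+O(1). The bound follows from Proposition 2.

If V={∞}, then (3.2) gives $n(k-C)\le|Y_n|_\infty\le n(k+C)$, and we may assume k>C. The stationary measure is supported on the union of the intervals $Y_n(D_\infty)$. By (3.3), this union is covered by $\#E_n$ intervals of length $O(e^{-n(k-C)})$. The Hochman–Solomyak theorem gives
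$$\liminf\tfrac1n\log\#E_n\ge(k-C)\min\Bigl(1,\frac h{k+C}\Bigr)\ge\min(h,k)-2C.\qquad∎$$

**Proposition 5.** $\alpha_S=\alpha_\infty=1$.

*Proof.* We show that $\alpha_U>1/2$ implies $\alpha_V=1$. The proposition follows by taking first V=S and then V={∞}.

Suppose $\alpha=\alpha_V<1$. Fix β with $1/2<\beta<\alpha_U$, and fix t>0 so small that
$$(1-\alpha)(\alpha-t)>t/2.\tag{5.4}$$
For any η>0, (∗∗) provides packings $W_1,W_2$ and numbers $n_1,n_2$ such that:

- on $W_1$ we have $|g|_V\le n_1$ and $|g|_U\le\eta n_1$, and $\#W_1\ge e^{(\alpha-\eta)n_1}$;
- on $W_2$ we have $|g|_U\le n_2$ and $|g|_V\le\eta n_2$, and $\#W_2\ge e^{(\alpha_U-\eta)n_2}$.

Consider the packing $W_1^iW_2^j$ with
$$i=\lfloor(1-\sqrt\eta)\,n/n_1\rfloor,\qquad j=\lfloor(1-\sqrt\eta)\,tn/n_2\rfloor .$$
Take η small and apply (∗∗). For all large n we obtain a level packing W with
$$k\le n+O(1),\qquad l\le tn+O(1),\qquad\log\#W\ge(\alpha+\beta t)n .$$

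Since β>1/2, for large n the minimum in Lemma 4 cannot be log #W. Hence $(1-\alpha)k\le tn/2+O(1)$. On the other hand, (3.1) gives
$$k\ge\log\#W-l-O(1)\ge(\alpha-t)n.$$
This contradicts (5.4). ∎

## 6. From maximal growth to finite index

Return to the original coordinates. Put $\mathbf G=\prod_{p\in S}\mathrm{SL}_2(\mathbb Q_p)$ and $K=\prod_{p\in S}\mathrm{SL}_2(\mathbb Z_p)$, so that Γ∩K=Δ. Give K volume 1. For N composed of primes in S, let K(N) be the principal congruence subgroup of K, and put Δ(N)=Γ∩K(N).

Let $T_Rf(z)=\int_{B(z,R)}f$. We use standard facts about its Selberg transform. On any quotient of ℍ by a Fuchsian group, $T_R$ is a function of the Laplacian. At the spectral value σ(1−σ) its multiplier is $\asymp e^{\sigma R}$, uniformly for 3/4≤σ≤1 and R≥1. At all larger spectral values the multiplier is no greater in absolute value.

**Lemma 6.** *The bottom of the spectrum of the Laplacian on $L^2(\Delta\backslash\mathbb H)$ is 0.*

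*Proof.* Fix t>0. By Proposition 5, for infinitely many n there are at least $e^{n-o(n)}$ elements with $|g|_\infty\le n$ and $|g|_S\le tn$. They lie in at most $e^{tn+o(n)}$ cosets Δg. So for one of these elements $g_0$, the point $z=g_0i$ satisfies
$$\#\{\gamma\in\Delta:d(i,\gamma z)\le n\}\ge e^{(1-t)n-o(n)}.$$

Let $\chi_z$ be the sum of the Δ-translates of the indicator function of B(z,1). Then $\langle T_{n+2}\chi_z,\chi_i\rangle\ge e^{(1-t)n-o(n)}$. Applying (3.1) to the elements $g_0^{-1}\gamma g_0$ gives
$$\|\chi_z\|^2\ll\#\{\gamma\in\Delta:d(z,\gamma z)\le2\}\ll e^{2tn}.$$
Thus $\|T_{n+2}\|\ge e^{(1-3t)n-o(n)}$. Since t is arbitrary, the lemma follows. ∎

For 0<ε<1/4, call an $L^2$ function *ε-low* if its Laplace spectral measure is supported in [0,ε(1−ε)]. Such functions are smooth. The next estimate is a pointwise form of the argument of Sarnak and Xue [SX].

**Lemma 7.** *Let $f\in L^2(\Delta(N)\backslash\mathbb H)$ be ε-low, and let z lie in a fixed compact subset of ℍ. Then*
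$$|f(z)|^2\ll_\varepsilon N^{-3+9\varepsilon}\|f\|^2 .$$

*Proof.* A matrix in SL₂(ℤ) congruent to 1 modulo N has trace congruent to 2 modulo N². Choose the trace, then the entry a, and then factor bc=ad−1 using the divisor bound. The case bc=0 contributes O(X/N+1) matrices of norm at most X. Altogether,
$$\#\{\gamma\in\Delta(N):\|\gamma\|\le X\}\ll X^\varepsilon(X^2/N^3+X/N+1).$$

Take $e^R=N^3$, and write $f=T_Rf_1$ with $\|f_1\|\ll e^{-(1-\varepsilon)R}\|f\|$. Two balls of radius R whose centres are at distance d≤2R meet in area $O(e^{R-d/2})$. By Cauchy–Schwarz and unfolding,
$$|f(z)|^2\ll\|f_1\|^2\sum_{\gamma\in\Delta(N),\ \|\gamma\|\ll e^R}\frac{e^R}{\|\gamma\|}\ll e^{-2(1-\varepsilon)R}\,e^{(1+\varepsilon)R}\,\|f\|^2 .$$
This is the stated bound. ∎

**Proof that Δ has finite index.** Consider functions F(z,x) on $\Gamma\backslash(\mathbb H\times\mathbf G)$ that are right-invariant under some K(N). Such a function lives on a disjoint union of hyperbolic orbifolds, one of which is Δ(N)\ℍ. Right translation by $\mathbf G$ is unitary and commutes with the Laplacian in z.

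Since vol K(N)≥N⁻³, Lemma 7 gives, for every ε-low K(N)-invariant F,
$$|F(z,1)|^2\ll N^{9\varepsilon}\|F\|^2,\tag{6.1}$$
locally uniformly in z.

Apply Lemma 1 to every p∈S and to both ω and ω⁻¹. Let $N_1$ be the square of a common denominator of all the resulting sets Φ. Fix ε with $N_1^{9\varepsilon}<2$. By Lemma 6 there is a K-invariant ε-low function F which is nonzero on the component Δ\ℍ.

For $\xi=gK\in\mathbf G/K$, viewed as a vertex of $X_S$, put $F_\xi(z,x)=F(z,xg)$. By the Cartan decomposition, $\langle F_\xi,F_{\xi'}\rangle$ depends only on the distances $d(\xi_p,\xi'_p)$, p∈S.

Fix p and use the coordinate of Lemma 1 at p.

*Claim. Suppose ξ and ξ′ differ only at p, where they are balls of the same radius. Then $\varphi(z)=F(z,\xi)-F(z,\xi')$ vanishes identically.*

Since F is Γ-invariant, we may apply a power of ω and assume that both balls lie in $\mathbb Z_p$. For $\gamma\in P_n$ put
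$$\Psi_\gamma=F_{\gamma\xi}-F_{\gamma\xi'} .$$
The balls $\gamma\xi_p$ and $\gamma\xi'_p$ have equal radius and lie in $\gamma\mathbb Z_p$. So in the tree they are equidistant from every ball contained in $\gamma'\mathbb Z_p$, for any other $\gamma'\in P_n$. It follows that the functions $\Psi_\gamma$ are pairwise orthogonal.

They are ε-low, have norm at most 2‖F‖, and are invariant under $K(N_0N_1^n)$, where $N_0$ depends only on ξ and ξ′. Bessel's inequality and (6.1) give
$$\sum_{\gamma\in P_n}|\varphi(\gamma^{-1}z)|^2=\sum_{\gamma\in P_n}|\Psi_\gamma(z,1)|^2\ll N_1^{9\varepsilon n}.$$

Let B⊂ℍ be any ball, and integrate over the bounded set ΩB. Since $P_n\subset\Omega$,
$$2^n\int_B|\varphi|^2\ll N_1^{9\varepsilon n}.$$
Letting n→∞ proves the claim.

The claim says that F(z,·) is invariant under the unipotent subgroup of $\mathrm{SL}_2(\mathbb Q_p)$ fixing the repelling point of ω. Using ω⁻¹, the same holds for the attracting point. These two subgroups generate $\mathrm{SL}_2(\mathbb Q_p)$.

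This applies to every p∈S, so F(z,ξ) does not depend on ξ. It is therefore a continuous Γ-invariant function of z, and it is constant because Γ is dense. A nonzero constant thus lies in $L^2(\Delta\backslash\mathbb H)$. So Δ\ℍ has finite area, and Δ has finite index in SL₂(ℤ). ∎

## 7. Proofs of the stated results

**Theorem A.** The finite index assertion has just been proved.

Suppose Γ contains a nontrivial unipotent element. By conjugation it contains two with different fixed points. Every rational unipotent has a positive power with integer entries. So Δ is non-elementary and contains a parabolic element. Beardon [Be] proved that such a Fuchsian group has critical exponent greater than 1/2.

The last assertion is a standard argument, due to Venkataramana (compare [BFML]). After passing to a subgroup of finite index, assume Γ≤Λ=SL₂(ℤ[1/T]). The closure $\overline\Gamma$ in $\prod_{p\in T}\mathrm{SL}_2(\mathbb Q_p)$ contains the closure of Δ, so it is open.

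Its projection to each factor is open and unbounded. It is therefore the whole factor, because proper open subgroups of $\mathrm{SL}_2(\mathbb Q_p)$ are compact. So $\overline\Gamma$ meets each factor in an open normal subgroup, which must be the whole factor. Thus Γ is dense in the product. This gives Λ=Γ·SL₂(ℤ), and so
$$[\Lambda:\Gamma]=[\mathrm{SL}_2(\mathbb Z):\Delta]<\infty.\qquad∎$$

**Theorem B.** For s=1 the statement is the classical fact that A and $B_r$ generate Γ₁(r) for r=1,2,3. Let s>1.

The Zariski-dense group $G_q$ contains an element of trace 2−|q|. This element is elliptic of infinite order over ℝ and hyperbolic at every prime dividing s. So $G_q$ is dense in SL₂(ℝ), and by Theorem A it has finite index in SL₂(ℤ[1/s]).

By Serre's theorem [Se], every finite-index subgroup of SL₂(ℤ[1/s]) contains a principal congruence subgroup. Hence $G_q$ is the intersection of SL₂(ℤ[1/s]) with the closure of $G_q$ in $\prod_{\ell\nmid s}\mathrm{SL}_2(\mathbb Z_\ell)$.

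In each factor, this closure contains all upper unipotent matrices and all lower unipotent matrices with entry in $r\mathbb Z_\ell$. If ℓ∤r, these generate $\mathrm{SL}_2(\mathbb Z_\ell)$. If ℓ|r, then for u=1+rx we have
$$\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}=\begin{pmatrix}1&0\\-r/u&1\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\r&1\end{pmatrix}\begin{pmatrix}1&-x/u\\0&1\end{pmatrix}.$$
By Gaussian decomposition, the closure therefore contains every matrix with a≡d≡1 and c≡0 modulo r. The reverse inclusion holds because both generators satisfy these congruences. Non-freeness was proved in Section 2. ∎

**Corollary C.** Evaluate finite continued fractions in $\mathbb P^1(\mathbb R)$. After changing the signs of alternate digits, their values are seen to form the orbit of ∞ under the group generated by z↦z+λ and z↦−1/z.

In the coordinate x=z/λ, these two maps are A and J. So the orbit is $G_q(\infty)\cup G_q(0)$.

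By Theorem B, a unimodular column over ℤ[1/s] is the first column of an element of $G_q$ exactly when it is congruent to (1,0) modulo r. It is the second column of an element exactly when its second entry is congruent to 1. In the latter case, add a multiple of the second column to the first to arrange c≡0.

The unimodular columns representing m/n are the multiples of (m,n) by units of ℤ[1/s]. These units reduce onto $\mathcal U$, which gives the stated conditions. ∎

**Corollary D.** Let $\Delta_0\le\mathrm{SL}_2(\mathbb Z)$ have exponent greater than 1/2 and non-discrete commensurator. The commensurator is Zariski dense, hence dense.

Every finite-index subgroup of $\Delta_0$ spans $M_2(\mathbb Q)$, so the commensurator normalizes this algebra. By the Skolem–Noether theorem its elements are scalar multiples of rational matrices, and their squares lie in SL₂(ℚ). It therefore contains a rational elliptic element ω of non-integral trace.

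By Theorem A, $\Gamma=\langle\Delta_0,\omega\rangle$ is commensurable with SL₂(ℤ[1/T]) for some nonempty T. Shalom and Willis [SW] proved that an infinite commensurated subgroup of such a group is commensurable with SL₂(ℤ[1/T′]) for some T′⊂T. Since Γ commensurates $\Delta_0$, the group $\Delta_0$ has finite index in SL₂(ℤ). ∎
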